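\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{{\rm(\roman{enumi})}}

\def\ZZ{{\mathbb Z}}\def\QQ{{\mathbb Q}}\def\RR{{\mathbb R}}\def\CC{{\mathbb C}}
\def\A{{\mathcal A}}\def\C{{\mathcal C}}\def\D{{\mathcal D}}\def\E{{\mathcal E}}
\def\P{{\mathcal P}}\def\O{{\mathcal O}}
\def\FT{{\mathfrak F}}\def\mm{{\mathfrak m}}
\def\Aut{{\rm Aut}}\def\Hom{{\rm Hom}}\def\Ext{{\rm Ext}}\def\End{{\rm End}}
\def\Stab{{\rm Stab}}\def\Sq{{\rm Sq}}\def\tr{{\rm tr}}\def\CF{{\rm CF}}
\def\ep{\varepsilon}

\begin{document}
\title[Cluster characters and Torelli groups]{Cluster characters, spherical twists and the residual nilpotence of derived Torelli groups of K3 surfaces}
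\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Johnson filtration shows that the Torelli group of a closed oriented real surface is residually torsion-free nilpotent. We prove a counterpart for derived categories of complex projective K3 surfaces of any Picard rank: the group generated by the double shift and the squares of all spherical twists is residually torsion-free nilpotent, hence bi-orderable. This group contains the deck group of Bridgeland's covering, which we show to be residually a finite $p$-group for every prime $p$.

The proof uses an analogue of trace functions on character varieties. We show that functions on semistable objects which satisfy the cluster multiplication formula extend uniquely to the derived category. This attaches linearly independent polynomials to the rigid objects, and squares of spherical twists act unipotently on their Taylor coefficients.
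\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $X$ be a complex projective K3 surface. The group $\Aut(\D^b(X))$ acts on $H^*(X,\ZZ)$, and its image is a known arithmetic group. The difficult part is the kernel $\Aut_0(\D^b(X))$, the derived Torelli group. Its basic elements are the double shift $[2]$ and the squares $T_S^2$ of the spherical twists of Seidel--Thomas (\cite{ST}). Our purpose is to show that the group generated by these elements has a Johnson filtration, whatever the Picard rank of $X$. We first describe the tool, and then the result.

\subsection{Cluster characters and rigid objects}
A mapping class group acts on a fundamental group and on its character variety. For a derived category we have no fundamental group, but the trace identity $\tr(a)\tr(b)=\tr(ab)+\tr(ab^{-1})$ does have a counterpart. For $\xi\in\Ext^1(A,B)$, write $B\to E_\xi\to A$ for the corresponding exact triangle. Serre duality gives a perfect pairing $\langle\xi,\eta\rangle$ between $\Ext^1(A,B)$ and $\Ext^1(B,A)$. A constructible function $f$ on objects, with values in a commutative ring, is a \emph{character} if $f(0)=1$, $f(A\oplus B)=f(A)f(B)$, and
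\begin{equation}\label{skein}
f(A\oplus B)=f(E_\xi)+\int_{\langle\xi,\eta\rangle=1}f(E_\eta)\,d\chi(\eta)
\end{equation}
for all $A,B,\xi$. The integral is taken with respect to the Euler characteristic. We call \eqref{skein} the \emph{skein relation}.

It is not clear from the definition that $\D^b(X)$ has any character. The first result determines all of them. Let $\Stab^\dagger(X)$ be the distinguished component of the space of stability conditions.

\begin{thm}[Theorem \ref{extension}]\label{intro-ext}
Let $(Z,\P)\in\Stab^\dagger(X)$. Any collection of characters of the categories $\P(\phi)$, $\phi\in\RR$, extends uniquely to a character of $\D^b(X)$.
\end{thm}

The trace functions of multicurves are linearly independent. The role of multicurves is played by the rigid objects, \emph{i.e.} those with $\Ext^1(E,E)=0$.

\begin{thm}[Theorem \ref{rigid} and cf. Theorem \ref{multicurve}]\label{intro-rigid}
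There is a character $F$ of $\D^b(X)$, with values in a polynomial ring over $\ZZ$, whose values on the isomorphism classes of rigid objects are linearly independent.
\end{thm}

\subsection{Derived Torelli groups of K3 surfaces}
Put
\[
\Sq(X):=\big\langle\,[2],\ T_S^2\ \big|\ S\in\D^b(X)\text{ spherical}\,\big\rangle .
\]
Let $\Aut^\dagger_0(\D^b(X))$ be the subgroup of $\Aut_0(\D^b(X))$ preserving $\Stab^\dagger(X)$. By \cite{BriK3} it is the deck group of a covering $\Stab^\dagger(X)\to\P_0^+(X)$ of a hyperplane complement, and
\[
\Aut^\dagger_0(\D^b(X))\subset\Sq(X)\subset\Aut_0(\D^b(X)),
\]
see Proposition \ref{generation}. The following is the main theorem.

\begin{thm}[Theorem \ref{main} and cf. Theorem \ref{Johnson}]\label{intro-main}
Let $X$ be a K3 surface of any Picard rank.
\begin{enumerate}
\item There are subgroups $\Sq(X)=J_1\supset J_2\supset\cdots$ such that $[J_k,J_l]\subset J_{k+l}$, every $J_k/J_{k+1}$ is torsion-free, and $\bigcap_kJ_k=\{{\rm id}\}$. In particular $\Sq(X)$ is residually torsion-free nilpotent.
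\item Every non-trivial element of $\Aut^\dagger_0(\D^b(X))$ survives in a finitely generated torsion-free nilpotent quotient of this group.
\end{enumerate}
\end{thm}

It follows that both groups are bi-orderable, and that $\Aut^\dagger_0(\D^b(X))$ is residually a finite $p$-group for every prime $p$. The same holds modulo even shifts (Corollary \ref{cor-main}).

Bridgeland conjectured that $\Stab^\dagger(X)$ is simply connected and is preserved by all autoequivalences (\cite[Conjecture 1.2]{BriK3}). We neither use nor prove this. It would identify all three groups above with $\pi_1(\P_0^+(X))$. Without it, our theorem does not cover the whole of $\Aut_0(\D^b(X))$.

The idea of the proof is as follows. The constant term of $F$ is a character fixed by all autoequivalences under consideration. A Gauss sum over a general linear group shows that $T_S^2$ is tangent to the identity at this fixed point, up to a sign and a shift. Hence $\Sq(X)$ acts unipotently on jets, and Theorem \ref{intro-rigid} shows that this action is faithful.

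\subsection{Related works}
Barbacovi--Kikuta (\cite{BK}) pursued the analogy between spherical twists and Dehn twists. They classified the groups generated by two spherical twists and computed the center of the group preserving $\Stab^\dagger(X)$; see also Savelyeva (\cite{Sav}). In Picard rank one, Bayer--Bridgeland (\cite{BB}) proved Bridgeland's conjecture. There $\Aut_0(\D^b(X))$ is the product of $\ZZ$ and a free group, so Theorem \ref{intro-main} is known in this case; see also \cite{NV}. For higher rank, Fan--Lee--Li (\cite{FLL}) have given a criterion for the contractibility of $\Stab^\dagger(X)$ and announced that it is always satisfied. This would identify $\Aut_0^\dagger(\D^b(X))$ with $\pi_1(\P_0^+(X))$, and Theorem \ref{intro-main} would then be a statement about the complement of an infinite hyperplane arrangement. The local fundamental groups of this arrangement are pure Artin groups of type ADE. Their residual torsion-free nilpotence is due to Falk--Randell (\cite{FR}) in type A and to Marin (\cite{Mar}) in general. Those proofs use iterated fibrations and Lawrence--Krammer representations respectively; ours uses neither.

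The relation \eqref{skein} comes from cluster algebras. It is the case of a one-dimensional subspace in the formula of Keller--Plamondon--Qin (\cite{KPQ}), which refines the multiplication formulas of \cite{CK,GLS,Pal}. In those works a character is built from a cluster-tilting object or from flags of submodules, and the formula is a theorem. We take the formula as a definition, and build characters from a stability condition by an argument in the style of Bergman's diamond lemma (\cite{Ber}). We read \eqref{skein} as a Fourier transform, in the spirit of Lusztig's change of orientation (\cite{Lus}), using an elementary case of the exponential functions of \cite{CL}. The action on a polynomial ring with one variable for each stable spherical object was suggested by the wall-crossing of stability data (\cite{KS}) and by the faithful braid group actions of Kashiwara--Kim--Oh--Park (\cite{KKOP}). Obtaining residual properties from jets goes back to Bass--Lubotzky (\cite{BL1}).

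\bigskip
\noindent{\bf Notation and Convention.}
\begin{itemize}
\item $X$ is a projective K3 surface over $\CC$, and $\D:=\D^b(X)$. A \emph{variety} is a reduced separated scheme of finite type over $\CC$; points are closed points.
\item $N$ is the algebraic Mukai lattice and $v(M)\in N$ is the Mukai vector, so that $(v(A),v(B))=-\chi(A,B)$. A \emph{root} is a class $\delta\in N$ with $\delta^2=-2$.
\item For a spherical object $S$ there are exact triangles
\[
\Hom^\bullet(S,M)\otimes S\to M\to T_SM,\qquad
T_S^{-1}M\to M\to\Hom^\bullet(M,S)^*\otimes S.
\]
The twist $T_S$ acts on cohomology as the reflection in the root $v(S)$.
\end{itemize}

\section{Preliminaries on traces, stability and constructible functions}

\subsection{Twisted complexes and traces}\label{sub-trace}
Let $\A$ be the dg-enhancement of $\D$ whose objects are bounded complexes of vector bundles and whose morphism complexes are Dolbeault complexes. Fix a non-zero holomorphic $2$-form $\Omega$. On endomorphisms of degree $2$ put $\tr(a):=\int_X\Omega\wedge{\rm str}(a)$. Then
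\[
\tr(da)=0,\qquad\tr(ab)=(-1)^{|a||b|}\tr(ba)
\]
hold on cochains. A \emph{twisted complex} is a finite direct sum of objects of $\A$ with a strictly upper triangular matrix $\alpha$ of degree one such that $d\alpha+\alpha^2=0$. Summing over diagonal entries extends $\tr$ to twisted complexes, with the same two properties. By Serre duality,
\[
\langle\xi,\eta\rangle:=\tr(\xi\eta)=-\langle\eta,\xi\rangle
\]
is a perfect pairing between $\Ext^1(A,B)$ and $\Ext^1(B,A)$. It can be computed on any twisted complexes representing $A$ and $B$.

Autoequivalences acting trivially on $H^{2,0}(X)$ preserve this pairing (\cite[Appendix A]{BB}). This applies to spherical twists and to $\Aut_0(\D)$. The shift $[1]$ preserves it up to sign. Since $E_{c\eta}\simeq E_\eta$ for $c\ne0$, all of these functors preserve the relation \eqref{skein}.

\subsection{Stability conditions}
Fix $\sigma=(Z,\P)\in\Stab^\dagger(X)$, see \cite{Bri1,BriK3}. We write $\phi^\pm(M)$ for the largest and smallest phase of $M\neq0$, and $m(M)$ for its mass, the sum of $|Z|$ over its Harder--Narasimhan (HN) factors. We use three known facts.
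\begin{itemize}
\item For each $C$, only finitely many classes of semistable objects satisfy $|Z|\le C$ (the support property).
\item For an exact triangle $B\to E\to A$ we have $m(E)\le m(A)+m(B)$ (\cite[Proposition 3.3]{Ike}).
\item The semistable objects of given class and phase form an Artin stack of finite type over $\CC$ (\cite[Theorem 1.4]{Tod}).
\end{itemize}

When $\phi$ is fixed and $M\in\P(\le\phi)$, we write
\begin{equation}\label{cut}
M_+\to M\to M_-,\qquad M_+\in\P(\phi),\quad M_-\in\P(<\phi)
\end{equation}
for the truncation triangle. Taking $\phi=\phi^+(M)$, define
\[
\kappa(M):=\big(m(M),\ \phi^+(M)-\phi^-(M),\ |Z(M_+)|\big),\qquad\kappa(0):=(0,0,0).
\]
We order triples lexicographically. Under a bound on the mass, the first and third entries take finitely many values, and the second lies in finitely many cosets of $\ZZ$. Hence the set of values of $\kappa$ is well-ordered.

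\begin{lem}\label{kappa}
Let $B\to E\to A$ be an exact triangle and $Y\in\D$. Suppose $A\oplus B\oplus Y\ne0$, and put $\phi:=\phi^+(A\oplus B\oplus Y)$.
\begin{enumerate}
\item $\kappa(E\oplus Y)\le\kappa(A\oplus B\oplus Y)$, and equality implies $\phi^+(E\oplus Y)=\phi$.
\item The inequality is strict if $A\in\P(\phi)$, $B\in\P(<\phi)$ and the triangle does not split.
\end{enumerate}
\end{lem}
\begin{proof}
In passing from $A\oplus B\oplus Y$ to $E\oplus Y$, the mass does not increase and the interval $[\phi^-,\phi^+]$ can only shrink. So we may assume that both are unchanged, and compare the third entries. Applying $\Hom(U,-)$ for $U\in\P(\phi)$, and using $\Hom(U,A[-1])=0$, shows that $0\to B_+\to E_+\to A_+$ is exact in $\P(\phi)$. This proves (i). In (ii), $E_+$ is a subobject of $A$. It is a proper one, as otherwise $E_+\to E$ would split the triangle.
\end{proof}

\subsection{Constructible functions}
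Let $R$ be a commutative ring. For a variety $V$, let $\CF(V)$ be the set of functions $V\to R$ with finite image and constructible fibers. Integration against the Euler characteristic along the fibers of a morphism preserves constructibility and satisfies Fubini's theorem. The integral of a function invariant under a torus action equals its integral over the fixed locus.

A \emph{family} over a variety $T$ is a perfect complex on $X\times T$; its derived fibers are denoted by $M_t$. A function $f$ on isomorphism classes in a full subcategory of $\D$ is \emph{constructible} if $t\mapsto f(M_t)$ is constructible for every family with fibers in that subcategory. Autoequivalences preserve families, being Fourier--Mukai transforms. A twisted complex whose matrix depends regularly on a point of an affine variety defines a family.

Given families $A_t,B_t$ over $T$, base change provides a finite stratification of $T$ into affine varieties over which the $\Ext^i(A_t,B_t)$ and $\Ext^i(B_t,A_t)$ form vector bundles. Over each stratum the Serre pairing is regular, and the cones of morphisms form a family over the total space of the bundle. In particular $\{t\mid A_t\simeq B_t\}$ is constructible, being the image of the set of morphisms with zero cone.

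\begin{lem}\label{HNfamily}
Let $M_t$ be a family of non-zero objects over $T$. After pullback along a surjective morphism of varieties $T'\to T$, the function $\kappa(M_t)$ is locally constant, and the triangles \eqref{cut} for $\phi=\phi^+(M_t)$ are given by two families and a section of their $\Ext^1$-bundle.
\end{lem}
\begin{proof}
The semistable objects of given class and phase are the fibers of a single family, and there are countably many choices of class and phase. Taking iterated extensions, we find countably many varieties $T_i$ with families $M^i$ having the stated properties, such that every non-zero object occurs as a fiber. The sets $\{(t,u)\in T\times T_i\mid M_t\simeq M^i_u\}$ are constructible, and their images cover $T$. Since $\CC$ is uncountable, finitely many of these images cover $T$. Let $T'$ be the disjoint union of locally closed pieces of the corresponding sets.
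\end{proof}

\subsection{Fourier transform}
For a variety $V$, let $\E(V)$ be the quotient of $\CF(V\times\mathbb A^1)$ by the functions independent of the coordinate $s\in\mathbb A^1$. We embed $\CF(V)$ in $\E(V)$ as the functions supported on $s=0$. For a perfect pairing $W'\times W\to\CC$ of vector spaces, define $\FT\colon\E(V\times W)\to\E(V\times W')$ by
\[
(\FT g)(x,\xi,s):=\int_{\eta\in W}g(x,\eta,s-\langle\xi,\eta\rangle)\,d\chi .
\]
It commutes with restriction to a point of $V$. Transforms in different variables commute, and their composite is the transform for the direct sum. A function on $W$ is \emph{conic} if it is invariant under scaling by $\CC^*$.

\begin{lem}\label{fourier}
\begin{enumerate}
\item $\FT$ is invertible, and its inverse is the transform for the pairing $(\eta,\xi)\mapsto-\langle\xi,\eta\rangle$.
\item If $g\in\CF(W)$ is conic, then $\FT g\in\CF(W')$ and
\[
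\FT g(\xi)=g(0)-\int_{\langle\xi,\eta\rangle=1}g(\eta)\,d\chi .
\]
For conic $g_1,g_2$ on two vector spaces, $\FT(g_1\boxtimes g_2)=\FT g_1\boxtimes\FT g_2$.
\item If a torus acts linearly on $W$ preserving $g\in\CF(W)$ and $\langle\xi,-\rangle$, then $\FT g(\xi)$ may be computed by integrating over the fixed subspace.
\item Let $W_2\subset W_1\subset W$ be subspaces. Suppose that $g$ is obtained from $\bar g\in\CF(W_1/W_2)$ by pullback and extension by zero. Then $\FT g$ is obtained in the same way from $\FT\bar g$ on $W_2^\perp/W_1^\perp$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The composite takes the value $\int_\eta\int_\xi g(x,\eta,s-\langle\xi,\eta-\eta'\rangle)$ at $(x,\eta',s)$. The point $\eta=\eta'$ contributes $g(x,\eta',s)$. For $\eta\neq\eta'$ the inner integral is independent of $s$.

(ii) By scaling, $u(s):=\int_{\langle\xi,\eta\rangle=s}g$ is constant for $s\ne0$. By localization, $u(0)=g(0)$. So $u$ is a constant plus $(u(0)-u(1))\mathbf 1_{s=0}$. External products correspond to convolution in $s$, and convolution with a constant is constant.

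(iii) This is localization on each level set of $\langle\xi,-\rangle$.

(iv) Integrate first over the cosets of $W_2$. If $\xi\notin W_2^\perp$, the result is independent of $s$. Otherwise the integrand is constant on each coset, and $\chi(W_2)=1$.
\end{proof}

\section{Mapping class groups and Torelli groups}
We recall two classical results for comparison. They are not used in the proofs. Let $\Sigma_g$ be a closed oriented surface of genus $g\ge2$, and $\mathcal I_g$ the group of mapping classes acting trivially on $H_1(\Sigma_g,\ZZ)$.

\begin{thm}[cf. \cite{BL2}]\label{Johnson}
Let $J_k$ be the group of mapping classes acting by inner automorphisms on the maximal $k$-step nilpotent quotient of $\pi_1(\Sigma_g)$. Then $J_1=\mathcal I_g$, $[J_k,J_l]\subset J_{k+l}$, the groups $J_k/J_{k+1}$ are torsion-free, and $\bigcap_kJ_k$ is trivial.
\end{thm}

A multicurve defines a function on $\Hom(\pi_1(\Sigma_g),{\rm SL}_2(\CC))$, namely the product of the traces along its components.

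\begin{thm}[cf. \cite{CM}]\label{multicurve}
The functions attached to the isotopy classes of multicurves without contractible components are linearly independent.
\end{thm}

\section{Characters}

\begin{dfn}
Let $\mathcal B$ be $\D$ or one of the categories $\P(\phi)$. A \emph{character} of $\mathcal B$ with values in $R$ is a constructible function $f$ on $\mathcal B$ such that $f(0)=1$, and such that $f(A\oplus B)=f(A)f(B)$ and \eqref{skein} hold for all $A,B\in\mathcal B$ and $\xi\in\Ext^1(A,B)$.
\end{dfn}

By Lemma \ref{fourier} (ii), the skein relation can be written as
\begin{equation}\label{skeinF}
f(E_\xi)=\FT\big[\eta\mapsto f(E_\eta)\big](\xi).
\end{equation}
The proof of the next theorem is postponed to Section \ref{section-proof}.

\begin{thm}\label{extension}
Let $\sigma=(Z,\P)\in\Stab^\dagger(X)$. For each $\phi\in\RR$, let $f_\phi$ be a character of $\P(\phi)$ with values in $R$. Then there is a unique character of $\D$ which restricts to $f_\phi$ for every $\phi$.
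\end{thm}

For the applications we fix a \emph{generic} $\sigma$, meaning that $Z(v)$ and $Z(w)$ are independent over $\RR$ whenever $v,w\in N$ are independent over $\QQ$. This removes only countably many real hypersurfaces. The non-zero objects of a given $\P(\phi)$ then have classes that are positive multiples of one primitive vector $v_0$.

Suppose that $v_0^2<0$. Stable objects satisfy $v^2=\dim\Ext^1-2$, so those in $\P(\phi)$ are spherical of class $v_0$. Any two of them have $\chi=2$. Thus one maps non-trivially to the other, and they are isomorphic. Hence $\P(\phi)=\{S^{\oplus n}\mid n\geq0\}$ for a single spherical object $S$.

Let $\Sigma$ be the set of isomorphism classes of $\sigma$-stable spherical objects, of all phases. Define a function with values in $\ZZ[x_S\mid S\in\Sigma]$ by
\[
F(S^{\oplus n}):=x_S^n\quad(S\in\Sigma,\ n\ge0),
\]
and by $F(M):=0$ for all other non-zero semistable $M$. This is a character of each $\P(\phi)$. Indeed, \eqref{skein} is trivial for $\xi=0$. A class $\xi\ne0$ occurs only when $v_0^2\ge0$, and then all terms vanish. We denote its extension to $\D$ by the same letter $F$.

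For a non-semistable object $M$, let $\xi\in\Ext^1(M_-,M_+)$ be the class of \eqref{cut} with $\phi=\phi^+(M)$. Any character $f$ satisfies
\begin{equation}\label{recursion}
f(M)=f(M_+)f(M_-)-\int_{\langle\xi,\eta\rangle=1}f(E_\eta)\,d\chi .
\end{equation}
By Lemma \ref{kappa} (ii), all objects on the right have smaller $\kappa$ than $M$. By induction, $F(M)$ is homogeneous of degree $v(M)$ for the $N$-grading $\deg x_S=v(S)$. The uniqueness in Theorem \ref{extension} shows that $F(M[2])$ is obtained from $F(M)$ by the substitution $x_S\mapsto x_{S[2]}$.

The first step of the next proof is Mukai's lemma (cf. \cite[Lemma 2.7]{HMS}).

\begin{lem}\label{mukai}
The HN factors of a rigid object $E$ are of the form $S^{\oplus n}$ with $S\in\Sigma$. They determine $E$ up to isomorphism.
\end{lem}
\begin{proof}
Let $B\xrightarrow{i}E\xrightarrow{p}A\xrightarrow{\xi}B[1]$ be the triangle \eqref{cut} for $\phi=\phi^+(E)$. In the associated spectral sequence for $\Ext^\bullet(E,E)$, the only differentials into and out of $\Ext^1(A,A)\oplus\Ext^1(B,B)$ have source $\Hom(B,A)$ and target $\Ext^2(A,B)=\Hom(B,A)^*$ respectively. Both spaces are zero, so $A$ and $B$ are rigid. By induction all HN factors are rigid. A non-zero rigid semistable object has $v^2<0$, which gives the first claim.

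Let $\zeta\in\Ext^1(A,B)$. Rigidity gives $i[1]\zeta p=0$, so $\zeta p=\xi u$ for some $u\colon E\to A$. Since $ui=0$, we have $u=ap$ with $a\in\End(A)$. Then $(\zeta-\xi a)p=0$, so $\zeta=\xi a+b[1]\xi$ with $b\in\End(B)$. Therefore the orbit of $\xi$ under $\Aut(A)\times\Aut(B)$ is open in $\Ext^1(A,B)$. There is at most one open orbit, so $A$ and $B$ determine $E$. The second claim follows by induction.
\end{proof}

\begin{thm}\label{rigid}
The polynomials $F(E)$, where $E$ runs through the isomorphism classes of rigid objects of $\D$, are linearly independent.
\end{thm}
\begin{proof}
Distinct elements of $\Sigma$ have distinct phases. Order the monomials lexicographically, giving priority to variables of higher phase. Induction on $\kappa$ using \eqref{recursion} shows the following for $M\in\P(\le\phi)$. The polynomial $F(M)$ involves only variables of phase at most $\phi$. Moreover, if $S\in\Sigma$ has phase $\phi$ and $M_+=S^{\oplus n}$, then
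\[
F(M)=x_S^nF(M_-)+(\text{terms of degree less than $n$ in }x_S).
\]
For the inductive step, recall from the proof of Lemma \ref{kappa} that $(E_\eta)_+$ is a proper subobject of $M_+$ when $\eta\ne0$.

Thus, if $E$ has HN factors $S_i^{\oplus n_i}$, the leading term of $F(E)$ is $\prod_ix_{S_i}^{n_i}$. By Lemma \ref{mukai}, distinct rigid objects have distinct leading monomials.
\end{proof}

\section{Squares of spherical twists}\label{section-twists}
In this section all constructible functions take values in $\QQ$, unless stated otherwise.

\subsection{The twist formula}
\begin{lem}\label{twist}
Let $S$ be a spherical object, $M\in\D$, and $g$ a constructible function on $\D$ satisfying \eqref{skein}. Suppose that $g$ vanishes on all objects of class $v(M)$ having a shift of $S$ as a direct summand. Then
\[
g(T_S^2M)=(-1)^{(v(S),v(M))}g(M).
\]
\end{lem}
\begin{proof}
Put $B:=T_SM$, $W^p:=\Hom(S,B[p])$ and $A:=\bigoplus_pW^p\otimes S[1-p]$. The evaluation map defines $\xi\in\Ext^1(A,B)$ with $E_\xi\simeq T_S^2M$. Serre duality gives
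\[
\Ext^1(B,A)=\bigoplus_pW^p\otimes\Hom(B,S[2-p])\simeq\bigoplus_p\End(W^p).
\]
We choose the signs in this identification so that $\langle\xi,\eta\rangle$ is the sum of the traces of the components $\eta_p$.

If all $\eta_p$ are invertible, then $\eta$ is the coevaluation map up to an automorphism of $A$, so $E_\eta\simeq T_S^{-1}B=M$. Otherwise, after an automorphism of $A$, the component of $\eta$ in one shifted copy of $S$ is zero. This copy splits off $E_\eta$, so $g(E_\eta)=0$. Hence \eqref{skeinF} gives
\[
g(T_S^2M)=g(M)\cdot\FT\big[\mathbf 1_{\prod_p{\rm GL}(W^p)}\big](\xi).
\]
Apply Lemma \ref{fourier} (iii) to conjugation by the diagonal torus. By Lemma \ref{fourier} (ii), the last factor becomes a product of $\sum_p\dim W^p$ copies of $\FT[\mathbf 1_{\CC^*}](1)=-1$. Finally $\sum_p\dim W^p\equiv(v(S),v(B))\equiv(v(S),v(M))$ modulo $2$.
\end{proof}

\subsection{The fixed character and its tangent space}
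Let $\ep(M)\in\ZZ$ be the constant term of $F(M)$. Then $\ep$ is a character, and $\ep(M)=0$ unless $v(M)=0$. Non-zero semistable objects have non-zero class, so by Theorem \ref{extension} no other character has this property. In particular $\ep$ is invariant under shifts and spherical twists.

A \emph{derivation} is a function $d$ such that $\ep+td$ is a character with values in $\QQ[t]/t^2$. In other words, $d$ is constructible, satisfies \eqref{skein}, and
\[
d(A\oplus B)=d(A)\ep(B)+\ep(A)d(B).
\]
By Theorem \ref{extension}, a derivation is determined by its values on semistable objects. We call $d$ \emph{periodic} if $d(M[2])=d(M)$ for all $M$.

\begin{prop}\label{tangent}
For every periodic derivation $d$, every spherical object $S$ and every $M\in\D$, we have $d(T_S^2M)=(-1)^{(v(S),v(M))}d(M)$.
\end{prop}
\begin{proof}
Suppose $v(M)\ne\pm v(S)$. If $S[j]\oplus Y$ has class $v(M)$, then both summands have non-zero class. Thus $d(S[j]\oplus Y)=0$, and Lemma \ref{twist} applies.

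Now let $\delta:=v(M)=\pm v(S)$, so the sign is $+1$. Since $\ep$ is supported in class zero, multiplying $d$ by the indicator function of the class $\delta$ gives another periodic derivation. So we may assume that $d$ is supported in class $\delta$. If no semistable object has class $\delta$, then $d=0$. Otherwise the semistable objects of class $\delta$ are the even shifts of one $S_0\in\Sigma$. The periodic derivations supported in class $\delta$ then form a line, spanned by
\[
d_0(Y):=\sum_{j\in\ZZ}\big(\text{coefficient of }x_{S_0[2j]}\text{ in }F(Y)\big).
\]
The autoequivalence $\Psi:=T_S\circ[1]$ fixes $\delta$, so $d_0\circ\Psi^{\pm1}=c^{\pm1}d_0$ for some $c\in\QQ^*$. The function $d_0$ is integer-valued and $d_0(S_0)=1$. Hence $c$ and $c^{-1}$ are integers, and $d_0$ is invariant under $\Psi^2=T_S^2\circ[2]$. By periodicity it is invariant under $T_S^2$.
\end{proof}

Note that $S$ was not assumed to be stable for any stability condition.

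\subsection{Functions of finite order}
Let $\QQ[\D]$ be the commutative algebra with basis the isomorphism classes $\{M\}$ and product $\{A\}\{B\}=\{A\oplus B\}$. We extend functions on $\D$ linearly to $\QQ[\D]$. Put $\mm:=\ker\ep$, and define a linear operator by $\partial\{M\}:=\{M[2]\}-\{M\}$. For $n\le0$ put $I_n:=\QQ[\D]$. For $n\ge1$ let $I_n$ be the span of the products
\begin{equation}\label{product}
(\partial^{k_1}a_1)\cdots(\partial^{k_r}a_r),\qquad a_i\in\mm,\quad\sum_i(k_i+1)\ge n .
\end{equation}
Then $I_1=\mm$ and $I_kI_l\subset I_{k+l}$. Since $\partial(ab)=(\partial a)b+a(\partial b)+(\partial a)(\partial b)$, we also have $\partial I_n\subset I_{n+1}$.

\begin{dfn}
Let $\C_n$ be the space of constructible functions $g$ on $\D$ such that $g(I_{n+1})=0$, and such that $g(-\oplus Y)$ satisfies \eqref{skein} for every $Y\in\D$. Thus $\C_n=0$ for $n<0$, and $\C_0=\QQ\ep$. Put $\C:=\bigcup_n\C_n$.
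\end{dfn}

For a spherical object $S$, define an automorphism of the algebra $\QQ[\D]$ by
\[
\tau_S\{M\}:=(-1)^{(v(S),v(M))}\{T_S^2M\}.
\]
It preserves $\ep$ and commutes with $\partial$, so it preserves each $I_n$. All objects in a given skein relation have the same class. Hence $g\mapsto g\circ\tau_S$ is an automorphism of $\C_n$, and so is $g\mapsto g\circ[2]$.

\begin{prop}\label{unipotent}
For $g\in\C_n$, the functions $g\circ\tau_S-g$ and $g\circ[2]-g$ lie in $\C_{n-1}$.
\end{prop}
\begin{proof}
The second function is $g\circ\partial$, which vanishes on $I_n$. For the first we may assume $n\ge1$. Let $a$ be a product as in \eqref{product}. Changing one factor at a time, we write $\tau_Sa-a$ as a sum of terms
\[
b\cdot\partial^k(\tau_Sa'-a'),\qquad a'\in\mm,\quad b\in I_{n-k-1}.
\]
For such $b$ and $k$, define $d(c):=g\big(b\cdot\partial^k(c-\ep(c))\big)$ for $c\in\QQ[\D]$. As a function on objects, $d$ is a linear combination of $\ep$ and of functions $M\mapsto g(M[2j]\oplus Y)$. So it is constructible and satisfies \eqref{skein}. It vanishes on $1$. It also vanishes on $I_2$, because $b\cdot\partial^kI_2\subset I_{n+1}$. As $I_2$ contains $\mm^2$ and $\partial\QQ[\D]$, the function $d$ is a periodic derivation. Proposition \ref{tangent} gives $d(\tau_Sa')=d(a')$. Therefore $g(\tau_Sa-a)=0$.
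\end{proof}

It remains to produce enough elements of $\C$. For a finite subset $\Lambda=-\Lambda$ of $N$, put
\[
\C_{n,\Lambda}:=\{g\in\C_n\mid g(M\oplus Y)=0\text{ whenever }v(M)\notin\Lambda\}.
\]

\begin{prop}\label{enough}
Let $a\in\QQ[\D]$ satisfy $F(a)\ne0$. Then $g(a)\ne0$ for some $n$, $\Lambda$ and $g\in\C_{n,\Lambda}$.
\end{prop}
\begin{proof}
Choose representatives $\Sigma_0\subset\Sigma$ modulo even shifts. Take variables $y_{S,k}$ of weight $k+1$, for $S\in\Sigma_0$ and $k\ge0$. Let $\widehat R$ be the completion of $\QQ[y_{S,k}]$ with respect to the weight. Consider the substitution
\[
x_{S[2j]}\longmapsto\sum_{k\ge0}\binom jk y_{S,k}\qquad(S\in\Sigma_0,\ j\in\ZZ).
\]
It is injective. Indeed, if $j$ ranges over $l$ distinct integers and we set $y_{S,k}=0$ for $k\ge l$, it becomes an invertible linear change of variables.

Let $\widehat F$ be the resulting character with values in $\widehat R$. We have $\widehat F(M[2])=\theta\widehat F(M)$, where $\theta$ is the automorphism $y_{S,k}\mapsto y_{S,k}+y_{S,k+1}$. The operator $\theta-1$ raises weights, and elements of $\widehat F(\mm)$ have no constant term. Thus $\widehat F(I_{n+1})$ involves only monomials of weight greater than $n$. So the coefficient $g_\mu$ in $\widehat F$ of a monomial $\mu$ of weight $n$ lies in $\C_n$.

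Give $y_{S,k}$ the degree $v(S)\in N$, and let $\Lambda$ consist of the degrees of the divisors of $\mu$ and their negatives. Since $\widehat F$ is multiplicative and homogeneous, $g_\mu\in\C_{n,\Lambda}$. Finally $\widehat F(a)\ne0$, so $g_\mu(a)\neq0$ for some $\mu$.
\end{proof}

\section{Proof of Theorem \ref{extension}}\label{section-proof}
In this section $\sigma$ need not be generic. Uniqueness follows from \eqref{recursion} by induction on $\kappa$. For existence, we use \eqref{recursion} as a definition and then verify all the other skein relations.

Let $f$ be a constructible function on $\D$. For $\xi\in\Ext^1(A,B)$ define the \emph{defect}
\[
\Delta(\xi):=f(E_\xi)-\FT\big[\eta\mapsto f(E_\eta)\big](\xi)\in R .
\]
We call the pair $(A,B)$ \emph{good} if $\Delta$ vanishes on $\Ext^1(A,B)$. By Lemma \ref{fourier} (i), this condition is symmetric in $A$ and $B$.

\subsection{Three objects}
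Fix $X_1,X_2,X_3\in\D$. For $i\ne j$ put $V_{ij}:=\Ext^1(X_j,X_i)$, and write $\xi_{ij}$ for a variable in $V_{ij}$. Let $\FT_{ij}$ be the transform which replaces $\xi_{ji}$ by $\xi_{ij}$, for the pairing $\tr(\xi_{ij}\xi_{ji})$. Since $\tr(\xi_{ji}\xi_{ij})=-\tr(\xi_{ij}\xi_{ji})$, we have $\FT_{ij}\FT_{ji}={\rm id}$.

\begin{lem}\label{three}
For each cyclic permutation $(i,j,k)$ of $(1,2,3)$, there is a constructible function $D_i(\xi_{ij},\xi_{ik},\xi_{jk})$ such that the following hold.
\begin{enumerate}
\item For fixed $\xi_{jk}$, the function $D_i(-,-,\xi_{jk})$ vanishes if and only if the pair $(X_i,E_{\xi_{jk}})$ is good.
\item $D_i(-,-,0)$ is the defect on $\Ext^1(X_j\oplus X_k,X_i)=V_{ij}\oplus V_{ik}$.
\item $D_1+\FT_{12}\FT_{13}D_2+\FT_{13}\FT_{23}D_3=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Represent the $X_i$ in $\A$, and realize each $V_{ij}$ as a space of cocycles. For $i\neq k$, choose a linear map $h$ from the coboundaries in $\Hom^2_\A(X_k,X_i)$ to $\Hom^1_\A(X_k,X_i)$ such that
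\begin{equation}\label{normal}
dh(c)=-c,\qquad\tr(h(c)\,\xi_{ki})=0\quad\text{for all }\xi_{ki}\in V_{ki}.
\end{equation}
The second condition is achieved by adding an element of $V_{ik}$, as the pairing is perfect.

Define $f_{ijk}(\xi_{ij},\xi_{ik},\xi_{jk})$ to be zero if $\xi_{ij}\xi_{jk}$ is not a coboundary. Otherwise let it be the value of $f$ on the twisted complex $X_i\oplus X_j\oplus X_k$ with matrix
\[
\begin{pmatrix}0&\xi_{ij}&\xi_{ik}+h(\xi_{ij}\xi_{jk})\\0&0&\xi_{jk}\\0&0&0\end{pmatrix}.
\]
This is a constructible function. Put $D_i:=f_{ijk}-\FT_{ij}\FT_{ik}f_{jki}$. Then (iii) is a telescoping sum, by $\FT_{ij}\FT_{ji}={\rm id}$.

For the other claims take $i=1$. Fix $\xi_{23}$, and let $Y=E_{\xi_{23}}$ be the twisted complex on $X_2\oplus X_3$. Consider the subspaces
\begin{align*}
U&:=\{(\xi_{12},\xi_{13})\mid\xi_{12}\xi_{23}\text{ is a coboundary}\}\subset V_{12}\oplus V_{13},\\
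U'&:=\{(\xi_{21},\xi_{31})\mid\xi_{23}\xi_{31}\text{ is a coboundary}\}\subset V_{21}\oplus V_{31}.
\end{align*}
The cocycles $(\xi_{12},\,\xi_{13}+h(\xi_{12}\xi_{23}))$ and $(\xi_{21}+h(\xi_{23}\xi_{31}),\,\xi_{31})$ define linear maps
\[
U\to\Ext^1(Y,X_1),\qquad U'\to\Ext^1(X_1,Y).
\]
Both are surjective: by subtracting coboundaries from a given cocycle, we first move its closed component into $V_{12}$ (resp. $V_{31}$) and then adjust the other component. By \eqref{normal}, the Serre pairing of these two cocycles is
\[
\tr(\xi_{12}\xi_{21})+\tr(\xi_{13}\xi_{31}).
\]
Since $U'\supset V_{21}$, we have $U'^\perp\subset V_{13}\subset U$, and hence also $U^\perp\subset U'$. The Serre pairing is perfect, so
\[
\Ext^1(Y,X_1)=U/U'^\perp,\qquad\Ext^1(X_1,Y)=U'/U^\perp,
\]
compatibly with the pairings.

The functions $f_{123}$ and $f_{231}$ are obtained from $f(E_\xi)$ and $f(E_\eta)$ on these quotients by pullback and extension by zero. By Lemma \ref{fourier} (iv), $D_1(-,-,\xi_{23})$ is obtained in the same way from the defect on $\Ext^1(Y,X_1)$. In particular $D_1$ is an ordinary constructible function, and (i) and (ii) hold.
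\end{proof}

\subsection{Construction}
Put $f:=f_\phi$ on $\P(\phi)$, and define $f$ on the other objects by \eqref{recursion}, using induction on $\kappa$. To make sense of the integral, we prove at the same time that $f$ is constructible on families whose fibers satisfy $\kappa\le\kappa_0$.

By Chevalley's theorem this may be checked after a surjective base change. So we may assume that the family is as in Lemma \ref{HNfamily}, and that the spaces $\Ext^1(M_+,M_-)$ form a vector bundle. On a component with semistable fibers, the claim is the hypothesis on $f_\phi$. On the other components, $f(M_\pm)$ and $f(E_\eta)$ for $\eta\ne0$ are constructible by induction. So is the fiberwise integral in \eqref{recursion}.

Let $A\in\P(<\phi)$ and $B\in\P(\phi)$. Taking $\xi=0$ in \eqref{recursion} gives $f(A\oplus B)=f(A)f(B)$. Therefore
\begin{equation}\label{HNgood}
\text{every pair in }\P(<\phi)\times\P(\phi)\text{ is good.}
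\end{equation}

\begin{lem}\label{mult}
\begin{enumerate}
\item $f(M\oplus M')=f(M)f(M')$ for all $M,M'\in\D$.
\item For $\xi\in\Ext^1(A,B)$ and $Y\in\D$, the defect of $(\xi,0)\in\Ext^1(A\oplus Y,B)$ is $f(Y)\Delta(\xi)$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) We use induction on $\kappa(M\oplus M')$. Put $\phi:=\phi^+(M\oplus M')$, and let $\xi,\xi'$ be the classes of the triangles \eqref{cut} for $M,M'$. Apply \eqref{HNgood} to $\xi\oplus\xi'$, and Lemma \ref{fourier} (iii) to the torus scaling $M'_+$ and $M'_-$ simultaneously. Only block diagonal extensions are fixed, so
\[
f(M\oplus M')=\FT\big[(\eta,\eta')\mapsto f(E_\eta\oplus E_{\eta'})\big](\xi,\xi').
\]
We claim that $f(E_\eta\oplus E_{\eta'})=f(E_\eta)f(E_{\eta'})$. For $(\eta,\eta')\ne0$ this follows from Lemma \ref{kappa} (ii) and induction. At the origin the left side is $f(M_+\oplus M'_+)f(M_-\oplus M'_-)$. Here the first factor splits because $f_\phi$ is a character, and the second splits by induction. This proves the claim. Now Lemma \ref{fourier} (ii) and \eqref{HNgood} give (i).

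(ii) Apply Lemma \ref{fourier} (iii) to the torus scaling $Y$, and use (i).
\end{proof}

\subsection{Proof}
It remains to show that every pair $(A,B)$ is good. We may assume that $A,B\ne0$ and that all pairs with $\kappa(A\oplus B)<\kappa_0$ are good. We treat the pairs with $\kappa(A\oplus B)=\kappa_0$ in three successive cases. Put $\phi:=\phi^+(A\oplus B)$, and apply Lemma \ref{three} to
\[
(X_1,X_2,X_3):=(A,B_+,B_-).
\]
Then $\kappa(X_1\oplus X_2\oplus X_3)=\kappa_0$, and $B\simeq E_{\xi_{23}}$ for some $\xi_{23}$. So it suffices to prove $D_1=0$.

\medskip\noindent
\emph{Case 1: $A\in\P(\phi)$.} We consider all triples with $X_1,X_2\in\P(\phi)$ and $X_3\in\P(<\phi)$ whose direct sum has $\kappa=\kappa_0$ and $\phi^+=\phi$.

By \eqref{HNgood} we have $D_3=0$. If $\xi_{31}\ne0$, then $\kappa(X_2\oplus E_{\xi_{31}})<\kappa_0$ by Lemma \ref{kappa} (ii). Thus $D_2$ is supported on $\xi_{31}=0$. It follows that $D_1=-\FT_{12}\FT_{13}D_2$ is independent of $\xi_{13}$. By Lemma \ref{mult} (ii) and the hypothesis on $f_\phi$,
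\[
D_1(\xi_{12},\xi_{13},0)=D_1(\xi_{12},0,0)=f(X_3)\Delta(\xi_{12})=0 .
\]
So $(X_1,X_2\oplus X_3)$ is good for every such triple. Exchanging $X_1$ and $X_2$, we find that $(X_2,X_3\oplus X_1)$ is good. This says that $D_2$ also vanishes on $\xi_{31}=0$. Hence $D_2=0$ and $D_1=0$.

\medskip\noindent
\emph{Case 2: $A\in\P(<\phi)$.} We consider all triples with $X_1,X_3\in\P(<\phi)$ and $0\ne X_2\in\P(\phi)$ whose direct sum has $\kappa=\kappa_0$.

By \eqref{HNgood} we have $D_2=0$. If $\xi_{12}\ne0$, then $\kappa(X_3\oplus E_{\xi_{12}})<\kappa_0$. Thus $D_3$ is supported on $\xi_{12}=0$, and so is $D_1=-\FT_{13}\FT_{23}D_3$. The pair $(X_1,X_3)$ has smaller total mass, so it is good, and
\[
D_1(0,\xi_{13},0)=f(X_2)\Delta(\xi_{13})=0 .
\]
So $(X_1,X_2\oplus X_3)$ is good for every such triple. Exchanging $X_1$ and $X_3$, we find that $D_3$ also vanishes on $\xi_{12}=0$. Hence $D_3=0$ and $D_1=0$.

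\medskip\noindent
\emph{Case 3: $A$ is arbitrary.} By Lemma \ref{kappa} (i), each pair $(X_2,E_{\xi_{31}})$ either has $\kappa<\kappa_0$ or falls under Case 1. Likewise each pair $(X_3,E_{\xi_{12}})$ either has $\kappa<\kappa_0$ or falls under Case 2. Hence $D_2=D_3=0$, and $D_1=0$.

\medskip
This completes the proof of Theorem \ref{extension}.\qed

\section{Preliminaries on Bridgeland's covering}
Consider the set of vectors in $N\otimes\CC$ whose real and imaginary parts span a positive plane. Let $\P^+(X)$ be its component containing $\exp(i\omega)$ for ample $\omega$, and let $\P^+_0(X)$ be the complement in $\P^+(X)$ of the hyperplanes $\delta^\perp$ for all roots $\delta$. We use the following results of \cite{BriK3}.
\begin{itemize}
\item[(B1)] The central charge defines a normal covering $\Stab^\dagger(X)\to\P_0^+(X)$ with deck group $\Aut_0^\dagger(\D)$ (Theorem 1.1).
\item[(B2)] Let $U(X)\subset\Stab^\dagger(X)$ be the locus where all $\O_x$ are stable of the same phase. A slice for the action of $\widetilde{\rm GL}{}_2^+(\RR)$ on $U(X)$ is the set $V(X)$ on which this phase is $1$ and $Z=(\exp(\beta+i\omega),-)$. It maps homeomorphically onto the complement, in the tube domain $\{\beta+i\omega\mid\omega\text{ ample}\}$, of the locally finite family of closed sets
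\[
H_\delta:=\{(\exp(\beta+i\omega),\delta)\in\RR_{\le0}\},
\]
where $\delta$ runs through the roots of positive rank (Section 11).
\item[(B3)] A boundary point $\sigma$ of $U(X)$ lying on only one wall has one of three types. In type $(A^+)$, the stable factors of $\O_x$ are a spherical bundle $A$, which maps to $\O_x$, and $T_A\O_x$. In type $(A^-)$ they are $T_A^{-1}\O_x$ and $A[2]$, which receives a map from $\O_x$. In the third type, some stable factor is a line bundle on a $(-2)$-curve. If $\sigma$ has type $(A^+)$, then $T_A^{-2}\sigma$ is a boundary point of type $(A^-)$ (Theorem 12.1).
\end{itemize}
Shifts, tensor products with line bundles, and $T_{\O_X}$ preserve $\Stab^\dagger(X)$ (\cite[proof of Proposition 7.9]{Har}). The next consequence is familiar to experts; we include a proof of the form we need.

\begin{prop}\label{generation}
For each pair of roots $\pm\delta$ one can choose a spherical object $S_\delta$ of class $\pm\delta$, so that $[2]$ and the $T_{S_\delta}^2$ lie in $\Aut_0^\dagger(\D)$ and normally generate this group. In particular $\Aut_0^\dagger(\D)\subset\Sq(X)$.
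\end{prop}
\begin{proof}
The space $\P^+(X)$ is a principal ${\rm GL}_2^+(\RR)$-bundle over a contractible domain. The sets $\delta^\perp\cap\P^+(X)$ form a locally finite family of connected complex hypersurfaces. So $\pi_1(\P_0^+(X))$ is normally generated by the rotation loop, whose monodromy is $[\pm2]$, and by one meridian for each $\pm\delta$. We must show that some meridian around $\delta^\perp$ has monodromy $T_S^{\pm2}$ with $v(S)=\pm\delta$. This assertion is invariant under autoequivalences preserving $\Stab^\dagger(X)$. Using line bundles, $T_{\O_X}$ and $[1]$, we may assume that $\delta=(r,c,s)$ with $r>0$.

On the tube domain consider the function
\[
z(w):=(\exp(w),\delta)=-\frac r2\Big(w-\frac cr\Big)^2-\frac1r .
\]
Choose a real ample class $\omega$ with $\omega^2=2/r^2$ which is orthogonal to no non-zero class in ${\rm NS}(X)$. Then $z$ has a simple zero at $w_0:=c/r+i\omega$. At $c/r+it\omega$ with $t>0$, a class $(r',c',s')$ has real central charge only if $rc'=r'c$. The equation $c^2-2rs=-2$ shows that $(r,c)$ is primitive. So $\delta$ is the only root of positive rank with this property. Therefore, near $w_0$, the image of $V(X)$ is the complement of $\{z\in\RR_{\le0}\}$.

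Put $w_1:=c/r+it\omega$ with $t<1$ close to $1$. Take a small meridian based at $w_1$ along which $\arg z$ runs from $-\pi$ to $\pi$. Lift it to a path with interior in $V(X)$, and let $\sigma_-,\sigma_+$ be its initial and final points. These are boundary points of $U(X)$. They lie on only one wall, since the classes with real central charge form a lattice of rank two. The third type in (B3) is excluded because $\omega$ is ample, and so $v(A)=\delta$.

Near a boundary point of type $(A^+)$, the phase of $A$ on $V(X)$ is slightly less than $1$, so ${\rm Im}\,z>0$. Near one of type $(A^-)$, the phase of $A[2]$ is slightly greater than $1$, so ${\rm Im}\,z<0$. Thus $\sigma_+$ has type $(A^+)$. Both $T_A^{-2}\sigma_+$ and $\sigma_-$ lie over $w_1$ and are limits of points of $V(X)$ with ${\rm Im}\,z<0$. A small half ball $\{{\rm Im}\,z<0\}$ at $w_1$ is connected, so its lift to $V(X)$ lies in one sheet of the covering. Hence $\sigma_-=T_A^{-2}\sigma_+$.

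The last assertion follows from $\Phi T_S\Phi^{-1}=T_{\Phi(S)}$.
\end{proof}

We also need a standard criterion for triviality. Fix an ample line bundle $\O(1)$.

\begin{lem}\label{identity}
If $\Phi\in\Aut_0(\D)$ satisfies $\Phi(\O(n))\simeq\O(n)$ for all $n\in\ZZ$, then $\Phi={\rm id}$.
\end{lem}
\begin{proof}
For $K:=\Phi(\O_x)$ we have $\Hom^\bullet(\O(-n),K)=\CC$ in degree zero, for all $n$. By Serre vanishing, $K$ is a sheaf with Hilbert polynomial $1$, hence the structure sheaf of a point. So $\Phi=(L\otimes-)\circ f_*$ for a line bundle $L$ and an automorphism $f$ (\cite[Corollary 5.23]{Huy}). Since $\Phi(\O_X)\simeq\O_X$, the bundle $L$ is trivial. An automorphism of a K3 surface acting trivially on cohomology is the identity.
\end{proof}

\section{The derived Torelli groups of K3 surfaces}

\subsection{Main results}
\begin{thm}\label{main}
Let $X$ be a complex projective K3 surface.
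\begin{enumerate}
\item There are subgroups $\Sq(X)=J_1\supset J_2\supset\cdots$ such that $[J_k,J_l]\subset J_{k+l}$, every $J_k/J_{k+1}$ is torsion-free, and $\bigcap_kJ_k=\{{\rm id}\}$.
\item Every non-trivial element of $\Aut^\dagger_0(\D)$ survives in a finitely generated torsion-free nilpotent quotient of $\Aut^\dagger_0(\D)$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $G\subset\Sq(X)\times\Hom(N,\{\pm1\})$ be generated by $([2],1)$ and all pairs $(T_S^2,(-1)^{(v(S),-)})$. An element $\gamma=(\Phi,s)$ of $G$ acts on $\QQ[\D]$ by
\[
\gamma\{M\}=s(v(M))\{\Phi M\},
\]
and on $\C$ by $g\mapsto g\circ\gamma^{-1}$. It preserves each $\C_n$ and each $\C_{n,\Lambda}$. By Proposition \ref{unipotent}, it acts trivially on each $\C_n/\C_{n-1}$.

The kernel of the surjection $G\to\Sq(X)$ has exponent at most $2$. A unipotent operator of finite order on a $\QQ$-vector space is the identity. Hence the action on $\C$ factors through $\Sq(X)$.

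We claim that every $\Phi\ne{\rm id}$ acts non-trivially on some $\C_{n,\Lambda}$. Choose a lift $\gamma\in G$. By Lemma \ref{identity}, there is a line bundle $L$ with $\Phi(L)\not\simeq L$. Both objects are rigid, so Theorem \ref{rigid} gives
\[
F(\gamma\{L\}-\{L\})=\pm F(\Phi L)-F(L)\ne0 .
\]
The claim now follows from Proposition \ref{enough}.

(i) Define
\[
J_k:=\{\Phi\in\Sq(X)\mid(\Phi-1)\C_n\subset\C_{n-k}\text{ for all }n\}.
\]
These are subgroups, and $J_1=\Sq(X)$. The identity
\[
\Phi\Psi\Phi^{-1}\Psi^{-1}-1=\big((\Phi-1)(\Psi-1)-(\Psi-1)(\Phi-1)\big)\Phi^{-1}\Psi^{-1}
\]
gives $[J_k,J_l]\subset J_{k+l}$. The map $\Phi\mapsto\Phi-1$ embeds $J_k/J_{k+1}$ in the $\QQ$-vector space $\prod_n\Hom(\C_n/\C_{n-1},\C_{n-k}/\C_{n-k-1})$, so this quotient is torsion-free. An element of $\bigcap_kJ_k$ acts trivially on $\C$, so it is the identity by the claim.

(ii) Let $\Gamma$ be the image of $\Aut_0^\dagger(\D)$ in ${\rm GL}(\C_{n,\Lambda})$. It acts trivially on the quotients of a finite filtration. So it is torsion-free nilpotent, by the argument in (i). If $v(S)\notin\Lambda$, then every $g\in\C_{n,\Lambda}$ vanishes on objects having a shift of $S$ as a summand. Lemma \ref{twist} then shows that $T_S^2$ acts trivially on $\C_{n,\Lambda}$.

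By Proposition \ref{generation}, $\Gamma$ is therefore normally generated by the images of $[2]$ and of the finitely many $T_{S_\delta}^2$ with $\delta\in\Lambda$. A nilpotent group with finitely generated abelianization is finitely generated. By the claim, the quotients $\Gamma$ detect all non-trivial elements.
\end{proof}

\begin{cor}\label{cor-main}
Let $H$ be $\Sq(X)$ or $\Aut_0^\dagger(\D)$.
\begin{enumerate}
\item $H$ and $H/\ZZ[2]$ are residually torsion-free nilpotent. In particular they are bi-orderable, $\Phi^n=\Psi^n$ with $n\neq0$ implies $\Phi=\Psi$ in these groups, and each of their non-trivial finitely generated subgroups surjects onto $\ZZ$.
\item $\Aut_0^\dagger(\D)$ and $\Aut_0^\dagger(\D)/\ZZ[2]$ are residually finite $p$-groups for every prime $p$.
\end{enumerate}
\end{cor}
\begin{proof}
We first show that the center of $H$ is $\ZZ[2]$. A central element $\Phi$ commutes with every $T_{\O(n)}^2$. By \cite[Theorem 1.2]{BK}, an autoequivalence commuting with a non-zero power of $T_S$ fixes $S$ up to shift. So $\Phi(\O(n))\simeq\O(n)[l_n]$. The space $\Hom^\bullet(\O(n),\O(n+1))$ is non-zero and concentrated in degree zero, so $l_n=l$ is independent of $n$. It is even since $\Phi$ acts trivially on $N$. Lemma \ref{identity} gives $\Phi=[l]$.

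If $\Phi\notin\ZZ[2]$, then some commutator $[\Phi,\Psi]$ is non-trivial. It survives in a quotient $\Gamma$ as in Theorem \ref{main}. Then $\Phi$ survives in $\Gamma/Z(\Gamma)$. This is a quotient of $H/\ZZ[2]$, and it is again torsion-free nilpotent. So the residual properties in Theorem \ref{main} pass to $H/\ZZ[2]$.

The remaining assertions in (i) hold for torsion-free nilpotent groups, and hence for subgroups of their products. For (ii), finitely generated torsion-free nilpotent groups are residually finite $p$-groups for every $p$ (\cite{Gru}).
\end{proof}

\subsection{Examples}
\begin{eg}
Let $S\in\Sigma$, and let $S[1]\to P\to S$ be the non-split triangle. The non-split extension in the opposite direction is the zero object. Hence $F(P)=x_Sx_{S[1]}-1$. In particular $\ep(P)=-1$, so the fixed character is not supported on the zero object alone.
\end{eg}

\begin{eg}
Let $S$ be spherical, and suppose that $\Hom^\bullet(S,M)$ is one-dimensional and lies in degree one. Then the same is true of $\Hom^\bullet(S[-1],T_SM)$. The skein relation for this pair reads
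\[
F(T_S^2M)=-F(M)+F(S[-1])F(T_SM).
\]
This exhibits the sign in Lemma \ref{twist}, together with the correction of higher order.
\end{eg}

\begin{eg}
Suppose that $X$ contains an ADE configuration of $(-2)$-curves $C_i$. The twists along the sheaves $\O_{C_i}(-1)$ generate the Artin group of the same type (\cite{ST,BT}). Its pure subgroup is generated by conjugates of their squares, so it lies in $\Sq(X)$. Thus Theorem \ref{main} contains the theorems of Falk--Randell and Marin for these types, including $E_8$.
\end{eg}

\end{document}
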